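# The Arnold conjecture for Hölder homeomorphisms (the critical exponent 1/3)

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the Arnold conjecture, in its original form, holds on every closed symplectically aspherical manifold for Hamiltonian homeomorphisms that are bi-Hölder of exponent greater than $1/3$ near their fixed points. The exponent is optimal: every closed connected symplectic manifold of dimension at least $4$ carries a bi-Hölder Hamiltonian homeomorphism of exponent $1/3$ with exactly one fixed point.

## Introduction

Let $(M^{2n},\omega)$ be a closed connected symplectic manifold. Write $\operatorname{Crit}M$ for the least number of critical points of a smooth function on $M$, $\operatorname{Fix}\phi$ for the number of fixed points of $\phi$, and $I_\omega:\pi_2(M)\to\mathbb R$ for integration of $\omega$. The Arnold conjecture is the inequality $\operatorname{Fix}\phi\ge\operatorname{Crit}M$ for Hamiltonian diffeomorphisms $\phi$.

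Building on Floer [F89] and Hofer [H88], Rudyak [R97] proved it when $I_\omega=0$, $c_1|_{\pi_2(M)}=0$ and $\operatorname{cat}M=2n$. The last two conditions were removed in [RO97] and [R98]. The first cannot simply be dropped [O26], [J26]. Here we weaken the remaining hypothesis, the smoothness of $\phi$.

A *Hamiltonian homeomorphism* is a homeomorphism which is a uniform limit of Hamiltonian diffeomorphisms. For such maps the conjecture holds on surfaces [Ma00]. For $n\ge2$, however, Buhovsky, Humilière and Seyfaddini [BHS18] constructed one with a single fixed point. What survives in general is a count of spectral invariants [BHS21], [AI24]; the difficulty is that one fixed point can carry several of them.

**Theorem A** (see 3.6). *Let $I_\omega=0$, and let $\phi$ be a Hamiltonian homeomorphism of $M$. Suppose that, near each fixed point, $\phi$ is $C^\alpha$ and $\phi^{-1}$ is $C^\beta$, where $0<\alpha,\beta<1$ and*
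$$\frac{\alpha}{1-\alpha}+\frac{\beta}{1-\beta}>1\tag{$*$}$$
*(e.g., $\alpha=\beta>1/3$). Then $\operatorname{Fix}\phi\ge 2n+1\ge\operatorname{Crit}M$.*

**Theorem B** (see 4.4). *If $n\ge2$, then $M$ admits a Hamiltonian homeomorphism $\phi$ with exactly one fixed point such that $\phi$ and $\phi^{-1}$ are $C^{1/3}$ and are smooth away from that point.*

Thus, for $I_\omega=0$ and $n\ge2$, *the Arnold conjecture holds for all bi-$C^\alpha$ Hamiltonian homeomorphisms if and only if $\alpha>1/3$.* I do not know whether $\phi\in C^\alpha$, $\alpha>1/3$, suffices with no assumption on $\phi^{-1}$.

The main step is Theorem 2.1, which implies that under $(*)$ an isolated fixed point carries only one action value. Young's integral [Y36] defines the action only for exponents above $1/2$, so we work with sheaf quantization and discard short bars at each scale. The dyadic summation in 2.3 is modelled on Young's. The local interchange of the factors of $M\times M$ is borrowed from [BHS21].

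The plan of Theorem B, to join the fixed points by an invariant tree and collapse it, is that of [BHS18]. The new ingredients are a singular twist which absorbs the differences of actions, and a collapse with Hölder estimates.

Coefficients are rational unless stated otherwise. The letter $C$ denotes constants which may change from line to line, and $B(x,r)$ is a ball.

## §1. Preliminaries on sheaves

**1.1. Recollection** ([Ta18], [GS14]). For $X=\mathbb R^d$, let $\mathcal T(X)$ consist of those $F\in D^b(X\times\mathbb R_t)$ which are unchanged by convolution in $t$ with $\mathbb Q_{[0,\infty)}$. We write $FG$ for convolution in $t$, fibrewise over $X$, and $\int dx$ for direct image with proper supports. Put $\mathbf e(S)=\mathbb Q_{\{t\ge S(x)\}}$. Shifts of degree are suppressed.

By base change and the projection formula, one computes with these symbols as with integrals. In particular,
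$$\mathbf e(S)\mathbf e(S')=\mathbf e(S+S'),\qquad \int\mathbf e(p(Q-q))\,dp=\text{the identity kernel}.\tag{1}$$

Set $\Lambda(F)=\{(x,\xi,t)\mid (x,t;-\xi,1)\in SS(F)\}$. If $\Lambda(F)$ has no point with $t$ in an open interval, then $F$ is constant in $t$ there.

We use the following estimate [GS14, Theorem 1.16]. For a linear projection $u(x,y)=x$, every point of $SS(Ru_!F)$ is a limit of points $(x_i;\xi_i)$ with $(x_i,y_i;\xi_i,\eta_i)\in SS(F)$ and $\eta_i\to0$.

For $c\ge0$ there is a natural morphism $\tau_c:F\to F\mathbf e(c)$. On stalks it maps $F_{x,t}$ to $F_{x,t-c}$.

**1.2. Definition.** (a) Objects $F,G$ are *$c$-close* if $\tau_{2c}$ factors as $F\to G\mathbf e(c)\to F\mathbf e(2c)$, and likewise with $F,G$ interchanged. This relation satisfies the triangle inequality and is preserved by products and integrals.

(b) $\Sigma_\ell(F)$ is the set of $t$ such that $\tau_\ell$ is non-zero on $H^*(F_{x,t})$ for some $x$.

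(c) An object of $\mathcal T(\mathrm{pt})$ is *approximable* if it is arbitrarily close to finite sums of *bars* $\mathbb Q_{[a,b)}$, $b\le\infty$.

**1.3. Proposition.** (i) *If $F,G$ are $c$-close, then $\Sigma_{\ell+2c}(F)\subset\Sigma_\ell(G)+c$.*

(ii) *If $F$ is an iterated extension of $F_1,\dots,F_k$, then $\Sigma_{k\ell}(F)\subset\bigcup\Sigma_\ell(F_i)+[0,k\ell]$.*

(iii) *$\Sigma_{(d+1)\ell}(\int_{\mathbb R^d}F)\subset\Sigma_\ell(F)+[0,d\ell]$.*

(iv) *Let $V,V'$ be approximable and killed by $\tau_h$. Then*
$$\Sigma_{2\ell}(V)+\Sigma_{2\ell}(V')\subset\Sigma_\ell(VV')+[-3h,3h],$$
$$\Sigma_{2\ell}(VV')\subset\Sigma_\ell(V)+\Sigma_\ell(V')+[-3h,3h].$$
*If $\Sigma_\ell(V)=\emptyset$, then $\tau_{2\ell}=0$ on $V$.*

*Proof.* Claims (i) and (ii) are diagram chases. For (iii), the spectral sequence for $R\Gamma_c(\mathbb R^d,F_t)$ has $d+1$ columns, and a morphism which vanishes on cohomology sheaves raises the filtration.

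For (iv), claim (i) reduces us to sums of bars. The product of two bars with origins $a,a'$ and lengths $l\le l'$ consists of two bars of length $l$, with origins $a+a'$ and $a+a'+l'$. ∎

**1.4. Recollection** ([GKS12], [GS14], [AI24]). Let $f:(q,p)\mapsto(Q,P)$ be the end of a compactly supported Hamiltonian isotopy of $\mathbb R^{2m}$. Let $S_f$ be the compactly supported primitive of $P\,dQ-p\,dq$. There is an invertible kernel $K_f(Q,q)\in\mathcal T(\mathbb R^m\times\mathbb R^m)$, with $|Q-q|$ bounded on its support, which has the following properties.

(a) It depends only on the homotopy class of the isotopy, and $K_{fg}=K_fK_g$ as operators.

(b) $\Lambda(K_f)\subset\{(Q,q;P,-p;S_f)\}$, and $\Lambda(K_fE)=\{(fz,t+S_f(z))\mid(z,t)\in\Lambda(E)\}$.

(c) $K_fE$ depends only on the Hamiltonian near the trajectories issuing from $\Lambda(E)$. If the Hamiltonian vanishes there, then $K_fE=E$. If it is linear there and generates the translation by $v=(a,b)$, then, up to a shift of $t$ by $O(|v|^2)$, $K_fE$ is
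$$(W_vE)(Q)=\mathbf e(b(Q-a))E(Q-a).$$

(d) The kernels of Hamiltonians $H,H'$ are $c$-close for every $c>2\int\sup|H_s-H'_s|\,ds$.

The *symbol* and the *trace* are
$$\sigma_f(q,P)=\int K_f(Q,q)\,\mathbf e(-P(Q-q))\,dQ,\qquad \operatorname{tr}K_f=\int K_f(q,q)\,dq=\int\sigma_f .$$
The first integral is proper, so (b) gives
$$\Lambda(\sigma_f)\subset\{(q,P;\ P-p,\,q-Q;\ S_f-P(Q-q))\}.\tag{2}$$
By (1), $K_f=\int\sigma_f\,\mathbf e(P(Q-q))\,dP$ and $\sigma_{fg}=\sigma_f\,\sharp\,\sigma_g$, where
$$(\sigma_2\,\sharp\,\sigma_1)(q,P)=\int\sigma_2(q',P)\,\sigma_1(q,p')\,\mathbf e((p'-P)(q'-q))\,dq'dp'.$$

For a $C^1$-small isotopy, $\sigma_f=\mathbf e(S)$, where $S$ is the classical generating function. Hence in general $\sigma_f=\int\mathbf e(S)\,d\xi$ for the usual broken-geodesic generating function, and the bars of $\operatorname{tr}K_f$ are those of generating function homology. Approximating generating functions uniformly by semialgebraic ones shows that the objects of $\mathcal T(\mathrm{pt})$ to which we apply 1.3(iv) are approximable.

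**1.5. Definition.** Fix a semialgebraic $C^2$-function $\chi\ge0$, supported in $(-1,1)^m$, with $\sum_{\nu\in\mathbb Z^m}\chi(q-\nu)=1$. Order the $2^m$ classes of $\mathbb Z^m$ modulo $2$. Let $a_\nu$ be the sum of the functions $\chi(\cdot-\nu')$ over the classes preceding that of $\nu$. For $A>0$ put
$$D_\nu=\{a_\nu(q/A)\le t/A^2<a_\nu(q/A)+\chi(q/A-\nu)\}.$$
The *packets of size $A$* at $x=(A\nu,p)$ are $\Pi_x=\mathbb Q_{D_\nu}\mathbf e(pq)$ and $\Pi_x^*=\mathbb Q_{D_\nu}\mathbf e(-pq)$. We set
$$\langle y|K|x\rangle=\int\Pi_y^*\cdot K\Pi_x,\qquad I_A=\mathbb Q_{[0,A^2)}.$$

Three properties will be used.

(a) $I_A\mathbf e(pq)$ is an iterated extension of $2^m$ direct sums of packets $\Pi_{(A\nu,p)}$. The same holds for $I_A\mathbf e(-pq)$ and $\Pi^*$.

(b) $\tau_{A^2}$ kills packets, and hence all their products and integrals. An object $V$ killed by $\tau_{A^2}$ is a direct summand of $I_AV$.

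(c) $\Lambda(\Pi_x)$ lies over $B(x,CA)$, and $\int\Pi_y^*E=0$ if $\Lambda(E)$ has no point over $B(y,CA)$. The latter is the microlocal Morse lemma [KS90], applied while one of the two graphs bounding $D_\nu$ moves to the other. In particular, $\langle y|K_f|x\rangle=0$ unless $f(B(x,CA))$ meets $B(y,CA)$.

## §2. The action of a bi-Hölder map

Let $f_k$ be compactly supported Hamiltonian diffeomorphisms of $\mathbb R^{2m}$. Suppose that near $0$ they converge uniformly to a local homeomorphism $F$ with $F(0)=0$, $F\in C^\alpha$ and $F^{-1}\in C^\beta$, where $(*)$ holds. Decreasing $\beta$ if necessary, we assume $\beta<1/2$.

Fix a compactly supported Hamiltonian diffeomorphism $\varphi$, and put $\varphi_s(z)=s\varphi(z/s)$.

**2.1. Theorem.** *Let $\eta>0$, let $s$ be sufficiently small, and put $h_k=f_k^{-1}\varphi_sf_k\varphi_s$. Then, for every $\varepsilon>0$ and all large $k$, the finite endpoints of the bars of $\operatorname{tr}K_{h_k}$ of length at least $\varepsilon$ lie in $[-\eta,\eta]$.*

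We write $f=f_k$ and $K=K_f$. Constants do not depend on $A$ or $k$, and statements involving $A$ are meant for $k\ge k(A)$. For such $k$, the maps $f^{\pm1}$ satisfy the Hölder inequalities near $0$ at all distances above any prescribed power of $A$.

Say that $\psi$ has *type* $(\epsilon,c)$ if $\sigma_\psi$ is $c$-close to an object whose $\Lambda$ lies in $\{|t|\le\epsilon\}$.

**2.2. Lemma.** *If $\psi$ has type $(\epsilon,c)$ and moves points by at most $R$, then $\psi^N$ has type $(N\epsilon+N^2R^2,\,2Nc)$.*

*Proof.* Suppose first that $\Lambda(\sigma_i)\subset\{|\xi|\le R_i,\ |t|\le\epsilon_i\}$ for $i=1,2$. We claim that
$$\Lambda(\sigma_2\,\sharp\,\sigma_1)\subset\{|\xi|\le R_1+R_2,\ |t|\le\epsilon_1+\epsilon_2+R_1R_2\}.\tag{3}$$
Take $t=t_1+t_2+(p'-P)(q'-q)$ as a coordinate in place of $t_2$. Then $\sigma_2\,\sharp\,\sigma_1$ is the direct image of $\sigma_1\boxtimes\sigma_2$ under a linear projection. In the estimate of 1.1, the components along $dt_1$, $dp'$ and $dq'$ tend to zero. Since the $\xi_i$ are bounded, in the limit we get
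$$q'-q=-\xi_1^{p},\qquad p'-P=-\xi_2^{q},\qquad \xi=\xi_1+\xi_2.$$
This proves (3).

Let $\sigma^0$ be $c$-close to $\sigma_\psi$, with $\Lambda(\sigma^0)\subset\{|t|\le\epsilon\}$. The function $t$ is bounded on $\Lambda(\sigma_\psi)$. So there is a diffeomorphism $\lambda$ of $\mathbb R$, with $0<\lambda'\le1$ and equal to the identity near $[-\epsilon,\epsilon]$, such that $|\lambda(t)|\le\epsilon+R^2$ on $\Lambda(\sigma_\psi)$.

The functor $\lambda_*$ has kernel $\mathbb Q_{\{t'\ge\lambda(t)\}}$, and $\lambda(t+c)\le\lambda(t)+c$. Hence it preserves $c$-closeness. Also $\lambda_*\sigma^0\cong\sigma^0$, because $\sigma^0$ is constant in $t$ for $|t|>\epsilon$. Thus $\sigma'=\lambda_*\sigma_\psi$ is $2c$-close to $\sigma_\psi$.

Since $\lambda_*$ multiplies $\xi$ by $\lambda'$, formula (2) gives $\Lambda(\sigma')\subset\{|\xi|\le R,\ |t|\le\epsilon+R^2\}$. The $N$-th $\sharp$-power of $\sigma'$ is $2Nc$-close to $\sigma_{\psi^N}$, and (3) bounds its $\Lambda$ as required. ∎

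**2.3. Lemma.** *There are $\theta>0$ and $0<\kappa\le\beta$ with the following property. Let $g$ be smooth, supported in a fixed small ball about $0$, with $\|g\|_{C^1}\le C$ and Hamiltonian flow $\varphi_g^T$. Then, for $0\le T\le CA$, the map $\psi_T=f^{-1}\varphi_g^Tf$ has type $(CA^\kappa,CA^{2+2\theta})$.*

*Proof.* Put $a=\alpha(1-\beta)/(1-\alpha)$. Condition $(*)$ says exactly that $a>1-2\beta$. Choose $b$ and an integer $N$ with
$$1-2\beta<b<a':=a-1/\log_2N .$$
Set $T_0=A^{1/b}$ and $\rho=T_0^{(1-\beta)/(1-\alpha)}$.

The flow $\psi_T$ is generated by $G=g\circ f$. Its mollification $\bar G$ at scale $\rho$ satisfies
$$|G-\bar G|\le C\rho^\alpha=CT_0^a,\qquad|\nabla\bar G|\le C\rho^{\alpha-1}=CT_0^{\beta-1}.$$
For the time-$T$ map of $\bar G$, the last coordinate in (2) is $\int_0^T((p(s)-P)\dot q-\bar G)\,ds$. This is $O(T^2T_0^{2\beta-2}+T)$. By 1.4(d), $\psi_T$ therefore has type $(CT\,T_0^{2\beta-1},\,CT\,T_0^a)$ for $T\le T_0$.

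For larger $T$ write $T=N^jT_1$ with $T_0/N<T_1\le T_0$. For $T'\ge T_1$, the map $\psi_{T'}$ moves points by at most $C{T'}^\beta$. Apply 2.2 successively $j$ times. The step from $T'$ to $NT'$ increases the ratio of $\epsilon$ to time by at most $CN{T'}^{2\beta-1}$, and it doubles the ratio of $c$ to time.

The increments form a decreasing geometric series, and $2^j\le CT_0^{-1/\log_2N}$. So $\psi_T$ has type $(CT\,T_0^{2\beta-1},\,CT\,T_0^{a'})$. These two numbers are at most $CA^{1-(1-2\beta)/b}$ and $CA^{1+a'/b}$. ∎

For packets of size $A$, put $\ell=A^{2+\theta}$ and
$$\mathcal S_A(y)=\bigcup_x\Sigma_\ell\langle y|K|x\rangle,\qquad\mathcal S'_A(y)=\bigcup_x\Sigma_\ell\langle x|K^{-1}|y\rangle .$$

**2.4. Lemma.** *Let $A$ and $|y|$ be small.*

(i) *The sets $\mathcal S_A(y)$ and $\mathcal S'_A(y)$ are non-empty.*

(ii) *If $A/2\le A'\le2A$, $|y-y'|\le CA$, $t\in\mathcal S_A(y)$ and $t'\in\mathcal S'_{A'}(y')$, then $|t+t'|\le CA^\kappa$.*

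*Proof.* (i) Suppose that $\mathcal S'_A(y)=\emptyset$. Put $E=K^{-1}\Pi_y$ and $\hat E(p)=\int E\,\mathbf e(-pq)\,dq$. By 1.5(a),(b) and 1.3(ii),(iv), the morphism $\tau_{C\ell}$ kills every $\hat E(p)$. By (1),
$$\Pi_y=KE=\int\hat E(p)\,K\mathbf e(p\,\cdot)\,dp.$$
Hence $\Sigma_{C\ell}(\Pi_y)=\emptyset$ by 1.3(iii). But over its centre $\Pi_y$ is a bar of length $A^2>C\ell$, a contradiction. For $\mathcal S_A(y)$ use the transposed kernel.

(ii) Let $x,x'$ correspond to $t,t'$. By 1.5(c), both lie within $CA^\beta$ of $f^{-1}(y)$. For $v=(a,b)$ set
$$w(v)=\int\Pi_{y'}(q+a)\,\Pi_y^*(q)\,\mathbf e(-bq)\,dq .$$
This object is supported in $|v|\le CA$, by 1.5(c), and hence in $|t|\le CA$. By (1), $\int w(v)W_v\,dv$ is the operator with kernel $\Pi_{y'}(Q)\Pi^*_y(q)$. Thus
$$\langle x'|K^{-1}|y'\rangle\,\langle y|K|x\rangle=\int w(v)\,\langle x'|K^{-1}W_vK|x\rangle\,dv.\tag{4}$$

Fix $v$ with $|v|\le CA$. Let $g$ be a linear function generating the unit-speed translation along $v$, cut off outside a fixed small ball. By 1.4(a),(c), the last factor in (4) is, up to a shift by $O(A^2)$,
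$$\langle x'|K_{\psi_{|v|}}|x\rangle=\int\sigma_{\psi_{|v|}}(q,P)\,Y(q,P)\,dq\,dP,$$
where
$$Y=\Pi_x(q)\,\mathbf e(-Pq)\int\Pi^*_{x'}(Q)\,\mathbf e(PQ)\,dQ .$$
On the support of $Y$, the variable $P$ is within $CA$ of the momentum of $x'$. Consequently $|t|\le CA^\beta$ there.

Use 2.3 to replace $\sigma_{\psi_{|v|}}$ by a $CA^{2+2\theta}$-close object which is constant in $t$ for $|t|>CA^\kappa$. The convolution of $Y$ with a constant sheaf is zero, so the new integral is supported in $|t|\le CA^\kappa$. By 1.3(i),(iii), the set $\Sigma_{CA^{2+2\theta}}$ of (4) lies in $[-CA^\kappa,CA^\kappa]$.

On the other hand, $A^{2+2\theta}\ll\ell$. So, by 1.3(iv), this set contains a point within $CA^2$ of $t+t'$. ∎

*Proof of 2.1.* Fix a small $r$ and choose $t_0\in\mathcal S_r(0)$. Let $A=2^{-j}r$ and $|y|\le r$. Join $0$ to $y$ by packets of sizes $r,r/2,\dots,A$, with consecutive centres at distance at most $C$ times their size. Summing the estimates of 2.4 along this chain, we get
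$$\mathcal S_A(y)\subset t_0+[-Cr^\kappa,Cr^\kappa],\qquad\mathcal S'_A(y)\subset-t_0+[-Cr^\kappa,Cr^\kappa].\tag{5}$$

Let $B$ be the ball of radius $Cs$ supporting the isotopy of $\varphi_s$. The natural isotopy of $h=h_k$ is supported in $B\cup f^{-1}B$. Take $s$ so small that $|S_{\varphi_s}|\le r^2$, and that this set and its successive images under the four factors of $h$ lie in $B(0,r/2)$. By 1.4(b), $\langle y|K_{\varphi_s}|x\rangle$ is supported in $|t|\le Cr^2$ for $|x|,|y|\le r$.

Let $x$ lie within $CA$ of $B\cup f^{-1}B$. By (1) and 1.5(a), $I_A^2\langle y|L_2L_1|x\rangle$ is an iterated extension of $4^m$ direct sums of objects
$$\int\langle y|L_2|(A\nu,p)\rangle\,\langle(A\nu',p)|L_1|x\rangle\,dp .$$
Apply this three times to $K_h=K^{-1}K_{\varphi_s}KK_{\varphi_s}$, with $L_2$ a single factor. If $A$ is small and $\langle y|L_2L_1|x\rangle\ne0$, then by 1.5(c) all packets in the non-zero terms are centred in $B(0,r)$. So (5) applies, and the contributions $t_0$ and $-t_0$ cancel. By 1.3 and 1.5(b),
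$$\Sigma_{C\ell}\langle y|K_h|x\rangle\subset[-Cr^\kappa,Cr^\kappa].$$

For the remaining $x=(A\nu,p)$ we have $K_h\Pi_x=\Pi_x$. In that case $\langle(A\nu',p)|K_h|x\rangle$ is supported in $[0,2A^2]$.

Finally, $I_A^2\operatorname{tr}K_h$ is an iterated extension of $4^m$ direct sums of objects $\int\langle(A\nu',p)|K_h|(A\nu,p)\rangle\,dp$. Hence its set $\Sigma_{C\ell}$ lies in $[-Cr^\kappa,Cr^\kappa]$.

If $A^2<\varepsilon$, every finite endpoint of a bar of $\operatorname{tr}K_h$ of length at least $\varepsilon$ produces a bar of length $A^2>C\ell$ in $I_A^2\operatorname{tr}K_h$, within $2A^2$ of that endpoint. It remains to choose $r$ with $Cr^\kappa<\eta/2$, then $s$, then $A$, and then $k$. ∎

## §3. The action and the Arnold conjecture

**3.1. Recollection.** Let $N$ be a closed symplectic manifold with $I_\omega=0$, and let $\psi$ be a non-degenerate Hamiltonian diffeomorphism of $N$. Its Floer complex is generated by contractible orbits. The *level* of a chain is the largest action occurring in it. The differential $d$ counts cylinders $u(s,t)$, whose energy is the drop in action. Inverses give dual complexes, and products give tensor products.

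In a moving frame, a cylinder is a $J_t$-holomorphic map which jumps by $\psi$ across the line $t=0$. We fix a compatible $J$ and take $J_t=J$ outside a strip about that line. We compress the strip until, by the Cauchy–Schwarz inequality, the $J$-length of every path $u(s,\cdot)$ is at most $2(\int|\partial_tu|^2_{J_t}dt)^{1/2}$.

We use two further facts.

(a) For a $\mathbb Q\pi_1(N)$-module $\mathcal M$, transport along $u(\cdot,1/2)$ defines the complex with coefficients in $\mathcal M$. Its homology is $H_*(N;\mathcal M)$, compatibly with exact coefficient sequences [OP16].

(b) Let $h$ be generated inside a Darboux ball. In action windows avoiding $0$, its Floer homology is the same in $N$ as in Euclidean space, since cylinders do not leave the ball (see [GT23]). In Euclidean space it equals generating function homology [V96, Theorem 2.1 and Lemma 3.2], [MO97]. So, away from $0$ and up to the sign convention for actions, the Floer barcode of $h$ is that of $\operatorname{tr}K_h$.

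**3.2. Lemma.** *Let $\psi_k$ converge uniformly to $\psi$, and let $O$ be a neighbourhood of the fixed point set of $\psi$. There is $\varepsilon>0$ such that, for large $k$, every cylinder of $\psi_k$ of energy less than $\varepsilon$ maps $\mathbb R\times[1/4,3/4]$ into $O$.*

*Proof.* Call $s$ *good* if $\int|\partial_tu(s,t)|^2dt<\varepsilon$. Every unit interval contains a good $s$. For such $s$ the path $u(s,\cdot)$ has length at most $2\sqrt\varepsilon$, and $\psi_k$ takes its end to its beginning. So it is close to the fixed point set of $\psi$. The mean value inequality gives $|du|\le C\sqrt\varepsilon$ on $\mathbb R\times[1/4,3/4]$, and the claim follows. ∎

**3.3. Definition.** A number $t$ is *$\varepsilon$-essential in $U$* if there are a chain $z$ and a cochain $\zeta$, both supported on fixed points in $U$, such that:

1. $z$ has level at most $t$, and $dz$ has level at most $t-\varepsilon$;
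2. $\zeta$ vanishes below level $t$, and $\zeta\circ d$ vanishes below level $t+\varepsilon$;
3. $\zeta(z)\ne0$.

These conditions involve only cylinders of energy less than $\varepsilon$ with an end in $U$.

They imply that $t$ is an endpoint of a bar of length at least $\varepsilon$. Indeed, take a basis adapted to the barcode. At level $t$, condition 1 excludes from $z$ the upper ends of shorter bars, while by condition 2 the cochain $\zeta$ vanishes on their lower ends.

**3.4. Lemma.** *Let $I_\omega=0$. Let $\phi_k$ be non-degenerate Hamiltonian diffeomorphisms of $M$, each with pairwise distinct actions, converging uniformly to a homeomorphism with finitely many fixed points. Surround these points by small disjoint balls $U_i$. Then there is $\varepsilon_0>0$ such that, for large $k$, there are numbers $c_0,\dots,c_{2n}$ with $c_{j+1}\le c_j-\varepsilon_0$, each of which is $\varepsilon_0$-essential for $\phi_k$ in some $U_i$.*

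*Proof.* Take $\varepsilon_0$ from 3.2 with $O=\bigcup U_i$. Write $d=d_0+d_1$, where $d_0$ counts the cylinders of energy less than $\varepsilon_0$. Trivialize the universal cover over each $U_i$. Then $d_0$ is block diagonal with respect to the balls, and on chains with coefficients in $\mathcal M$ it acts as $d_0\otimes1_{\mathcal M}$.

We use the Berstein–Schwarz classes [B76]. Let $\pi=\pi_1(M)$, and let $I\subset\mathbb Q\pi$ be the augmentation ideal. Put $a_0=[M]$ and $a_{j+1}=\partial a_j$, where $\partial$ is the connecting map of
$$0\to I^{\otimes(j+1)}\to\mathbb Q\pi\otimes I^{\otimes j}\to I^{\otimes j}\to0 .$$
Since $I_\omega=0$, the class $[\omega]$ comes from $H^2(\pi;\mathbb R)$. So $[M]$ has non-zero image in $H_{2n}(\pi;\mathbb Q)$. The middle modules are free, so the connecting maps for $\pi$ are injective in positive degrees. Hence $a_0,\dots,a_{2n}$ are all non-zero.

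Let $c_j$ be the least level of a cycle representing $a_j$, and let $z$ be such a cycle. If $\iota$ is a $\mathbb Q$-linear splitting of the sequence above, then $a_{j+1}$ is represented by $d\iota z=d_1\iota z-\iota d_1z$. Thus $c_{j+1}\le c_j-\varepsilon_0$.

Write $z=x\otimes\mu+(\text{lower terms})$. By minimality, some linear functional $\zeta$ with $\zeta(z)\neq0$ vanishes on all boundaries and on all chains of level less than $c_j$. Choose a linear form $\mu^*$ with $\mu^*(\mu)=1$.

The rational chain $(1\otimes\mu^*)z$ and cochain $\zeta(\cdot\otimes\mu)$ satisfy conditions 1–3 of 3.3, since these involve only $d_0$. So do their components in the ball containing $x$. ∎

**3.5. Lemma.** *Let non-degenerate $\Phi_k$ converge uniformly to a homeomorphism of $N$ whose only fixed point in a closed ball $U$ is its centre. Let $h_k$ be generated in a Darboux ball, with $h_k=\Phi_k$ near $U$. Then, for every sufficiently small $\varepsilon_1>0$ and all large $k$, there is $b_k$ with the following property. If $t$ is $\varepsilon_1$-essential for $\Phi_k$ in $U$, then $t+b_k$ is $\varepsilon_1$-essential for every small non-degenerate perturbation of $h_k$ away from $U$.*

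*Proof.* Write the perturbed map as $\Phi_k\Xi$, so that $\Xi$ is the identity on $U$. We may assume that $\Phi_k$ has a contractible orbit starting in $U$. The corresponding orbit of $h_k$ is contractible too. Hence the $\Xi$-orbits of the points of $U$ are contractible, with a common action $b_k$.

Describe the cylinders of $\Phi_k\Xi$ by the data for $\Phi_k$ together with a second jump, by $\Xi$, across $t=1/2$. The accompanying path from $J$ to $\Xi^*J$ can be taken constant on $U$. By 3.2, a $\Phi_k$-cylinder of small energy with an end in $U$ lies in $U$ for $1/4\le t\le3/4$. So it is also a cylinder for $\Phi_k\Xi$.

Conversely, let $u$ be a cylinder for $\Phi_k\Xi$ of energy less than $\varepsilon_1$ with an end in $U$. The lines $t=1/4$ and $t=3/4$ have speed at most $C\sqrt{\varepsilon_1}$. Suppose that $s$ is good and $u(s,1/4)\in\frac12U$. Then the path $u(s,\cdot)$ is short and its second jump is trivial. So, as in 3.2, $u(s,1/4)\in\frac14U$.

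By induction from the end, this holds for all good $s$. Thus $\mathbb R\times[1/4,3/4]$ is divided into rectangles whose boundaries are mapped into $\frac12U$. By the monotonicity lemma in $U$, the rectangles themselves are mapped into $U$, provided $\varepsilon_1$ is small independently of $k$.

The two sets of cylinders therefore coincide, together with their linearized operators and orientations. Making the other cylinders regular by a small perturbation does not alter these counts. ∎

**3.6. Theorem.** *Under the hypotheses of Theorem A, $\operatorname{Fix}\phi\ge2n+1\ge\operatorname{Crit}M$.*

*Proof.* The second inequality is due to Takens [T68]. Suppose that $\operatorname{Fix}\phi\le2n$, and choose $\phi_k\to\phi$ as in 3.4. After passing to a subsequence, there is a fixed point $x$ in whose ball two numbers $c,c'$ are $\varepsilon_0$-essential, with $c-c'\ge\varepsilon_0$.

Let $(z,\zeta)$ and $(z',\zeta')$ be the corresponding pairs, and put $\Phi_k=\phi_k^{-1}\times\phi_k$. The chain $\zeta'\otimes z$ and the cochain $z'\otimes\zeta$ show that $c-c'$ is $\varepsilon_0$-essential for $\Phi_k$ near $(x,x)$. By symmetry, so is $c'-c$.

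Take Darboux coordinates centred at $x$. Restrict $\phi_k\times\mathrm{id}$ to a fixed small ball and extend it, by the Alexander trick, to a compactly supported Hamiltonian diffeomorphism $f_k$ of $\mathbb R^{4n}$. Let $\varphi$ be a compactly supported Hamiltonian diffeomorphism equal to $(z_1,z_2)\mapsto(z_2,z_1)$ near $0$.

Choose $s$ as in 2.1 with $\eta=\varepsilon_0/2$, and so small that $h_k=f_k^{-1}\varphi_sf_k\varphi_s$ is generated inside the chart. On a neighbourhood of $0$ independent of $k$ we have $h_k=\Phi_k$.

By 3.5 and 3.1(b), the numbers $b_k\pm(c-c')$ are endpoints of bars of $h_k$ of length at least $\varepsilon_1$, where $\varepsilon_1<\varepsilon_0/2$ does not depend on $k$. One of them has absolute value at least $\varepsilon_0$. This contradicts 2.1. ∎

## §4. The exponent 1/3

In this section $n\ge2$ and $I_\omega$ is arbitrary. Points of $\mathbb R^{2n}$ are written $(q,p,w)\in\mathbb R\times\mathbb R\times\mathbb R^{2n-2}$. For small $\theta>0$ consider the Liouville field
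$$Z_0=\theta q\,\partial_q+(1-\theta)p\,\partial_p+\tfrac12w\,\partial_w .$$

**4.1. Lemma.** *Let $Z$ be a Liouville field of linear growth on $\mathbb R^{2n}$, with $\langle Z,z\rangle\ge c|z|^2$ for large $|z|$, where $c>0$. Let $\Gamma$ be the set of points with bounded forward orbit. Then there is a map $G_Z$ which collapses $\Gamma$ to $0$, is a symplectomorphism off $\Gamma$, and takes $Z$ to the radial field $z/2$ near $\Gamma$. Outside any given neighbourhood of $\Gamma$ it agrees with a symplectomorphism of $\mathbb R^{2n}$.*

*Proof.* The field $Z-z/2$ has a Hamiltonian of quadratic growth. Cut this Hamiltonian off far away by a slowly varying function of $\log|z|$. Then $Z$ becomes radial outside a ball $B(0,R)$ and still points outward on all large spheres.

The symplectomorphisms $e^{-t/2}Z^t$ become stationary at a point once its orbit leaves $B(0,R)$. They map the remaining points into $B(0,Re^{-t/2})$. Let $G_Z$ be their limit. ∎

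**4.2. Construction.** Choose a Morse function with critical points $x_0,\dots,x_m$, where $x_0$ and $x_m$ are the only local extrema. Note that $m\ge2$. Composing with a diffeomorphism, we arrange that its Hamiltonian flow $\varphi^s$ is linear in Darboux coordinates near each $x_i$:

- near the extrema it is $\zeta\mapsto e^{\pm \mathrm i s}\zeta$, $\zeta\in\mathbb C^n$;
- near the saddles it is $(q,p,w)\mapsto(e^{\pm s}q,e^{\mp s}p,B_i^sw)$, where the first sign is $(-1)^i$.

Let $X$ be the generating field, and put $M_0=M\setminus\{x_i\}$. Take a metric which is Euclidean in these charts and rescale it conformally so that $|X|=1$. Then $M_0$ has scale-invariant ends. Distances in 4.2 and 4.3 refer to this metric.

*Almost invariant curves.* Any point of $M_0$ can be joined to any other by a curve with $|\dot\gamma-X|<10^{-3}$ which is an orbit near its ends. Indeed, the reachable set $O$ is open, and $\varphi^s(\bar O)\subset O$ for $s>0$. The open set $O\setminus\varphi^s(\bar O)$ has symplectic volume zero, so it is empty. Hence $O$ is closed, and $O=M_0$.

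By general position we obtain disjoint embedded curves $\gamma_i:\mathbb R\to M_0$, $0\le i<m$, with $|\dot\gamma_i-X|<10^{-3}$. The curve $\gamma_i$ joins $x_i$ and $x_{i+1}$, running from the even index to the odd one. Near a saddle the two adjacent curves are the orbits forming the two halves of the $q$-axis. Near an extremum the curve is a spiral $e^{(\pm10^{-4}\pm\mathrm i)s}\zeta_0$. The closure $\Gamma$ of their union is an arc.

Choose $\delta>0$ much smaller than the radius of a tubular neighbourhood of these curves, and put $\epsilon=\delta/200$. For small $\delta$, the map $\varphi^\delta$ moves every point of $M_0$ by at least $\delta/2$. Also, $\varphi^\delta\gamma_i(s)$ is within $\epsilon/2$ of $\gamma_i(s+\delta)$.

*The twist.* The set $\{|\zeta_1|^2\ge1/2\}\subset S^{2n-1}$ misses a point, so it has a contact embedding into the standard $\mathbb R^{2n-1}$. Contact dilations shrink the image without changing the ratio of the extreme values of the conformal factor.

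The half-space $\{q>0\}$, with the field $Z_0$, is the symplectization of the standard contact space $\{q=1\}$. So we obtain a symplectic embedding
$$\iota:\{\zeta\in\mathbb C^n\setminus0\mid|\zeta_1|^2\ge|\zeta|^2/2\}\to\{q>0\}$$
which takes the radial field $\zeta/2$ to $Z_0$, and takes a ray in the $\zeta_1$-plane to the half-axis. We may assume that $|p|,|w|\le\theta q$ on its image for $q\le1$. On each sphere $|\zeta|=\mathrm{const}$, the function $q\circ\iota$ varies by a factor of at most $C^\theta$, with $C$ independent of $\theta$. Take $\theta$ so small that the images of small spheres have diameter less than $\epsilon/4$.

Let
$$H=\chi_1(|\zeta_1|^2/|\zeta|^2)\,\chi_2(|\zeta|^2).$$
Here $\chi_1$ is $0$ near $[0,1/2]$ and $1$ near $1$, while $\chi_2$ is $1$ near $0$ and has small support. The flow $\Psi^a$ of $H$ preserves all $|\zeta_j|$. Near $0$ it rotates the coordinates through angles which are homogeneous of degree $-2$. So, with $r=\max(|\zeta|,|\zeta'|)$,
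$$|\Psi^a\zeta-\Psi^a\zeta'|\le C\min(r,\ r^{-2}|\zeta-\zeta'|)\le C|\zeta-\zeta'|^{1/3}.\tag{6}$$
Cutting $H$ off near $0$ shows that $\Psi^a$ is a Hamiltonian homeomorphism.

Using $\pm\iota$, insert one such twist at a saddle end of each $\gamma_i$, and let $\Psi$ be their product. The function $H$ equals $1$ at one end of $\gamma_i$ and $0$ at the other. Hence $\gamma_i$ sweeps out area $\pm a$ in time $a$. So we can choose the times $a$ in such a way that the $\epsilon$-close curves
$$c_0=\varphi^\delta\Psi\gamma_i,\qquad c_1=\gamma_i(\cdot+\delta)$$
enclose zero total area for each $i$. The two curves coincide near a saddle, and along a spiral the area converges geometrically.

**4.3. Lemma.** *There is a Hamiltonian homeomorphism $\psi$, smooth on $M_0$ and equal to the identity near the saddles, such that $\phi_1=\psi\varphi^\delta\Psi$ preserves $\Gamma$ and has no fixed point in $M_0$. Near each extremum, $\phi_1$ commutes with a contracting similarity which preserves the spiral.*

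*Proof.* We use the $h$-principle for curves, cf. [BHS18]. In a simply connected exact symplectic manifold of dimension at least $4$, two properly embedded arcs which agree near their ends and enclose zero area are related by a compactly supported Hamiltonian isotopy. To see this, take a smooth isotopy, keep the area constant by inserting a small helix, and extend the resulting exact isotopy.

Cut $\mathbb R$ into intervals $J_j$ of length $3\epsilon$, and let $N_j$ be the $\epsilon$-neighbourhood of $c_1(J_j)$. The sets $N_j$ with $j$ even are disjoint. In each of them choose a compactly supported Hamiltonian diffeomorphism taking $c_0$ to $c_1$ near $J_j$.

We may compose it with the flow of a bump function which is constant near $c_1(J_j)$. This transfers any prescribed area between the two adjacent odd pieces. Since the total area is zero, we can make every odd piece enclose zero area with its counterpart in $c_1$. We do so with no moves near the saddles, and with moves which are periodic under a similarity along the spirals.

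After an arbitrarily small perturbation, each odd piece misses the other pieces of $c_1$. Apply the $h$-principle to the piece $j$ in $N_{j-1}\cup N_j\cup N_{j+1}$, with the other pieces deleted. Do this first for $j\equiv1$ and then for $j\equiv3\pmod4$, again periodically along the spirals.

The product $\psi$ of all these moves takes $c_0$ to $c_1$ and moves points by less than $30\epsilon$. Since $31\epsilon<\delta/2$, no fixed point is created. ∎

**4.4. Theorem.** *There is a Hamiltonian homeomorphism $\phi$ of $M$ with exactly one fixed point such that $\phi^{\pm1}$ are $C^{1/3}$ and are smooth away from that point.*

*Proof.* We first straighten $\Gamma$. Each spiral is an orbit of a linear Liouville field $Y$. For a suitable unitary matrix $U$, the germ $G_Y^{-1}UG_{Z_0}$ takes $Z_0$ to $Y$ and a half-axis to the spiral.

Use these germs at the extrema and the given charts at the saddles. By the isotropic neighbourhood theorem they extend to a symplectic chart in which $\Gamma$ is the segment $[0,m]$ of the $q$-axis and $x_i$ is the point $q=i$. The chart is smooth except at the two ends. By 4.1, it agrees with a smooth chart outside arbitrarily small neighbourhoods of the ends.

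Choose $g$ with $|g'|\le2$, equal to $q-i$ near each $i=0,\dots,m$ and affine outside $[0,m]$. Put
$$Z=\theta g(q)\,\partial_q+(1-\theta g'(q))p\,\partial_p+\tfrac12w\,\partial_w .$$
This Liouville field equals $Z_0$ near each $x_i$, and its set of bounded forward orbits is $\Gamma$. Let $G=G_Z$.

By the last claim of 4.1, after composing $G$ with a smooth symplectic chart we can extend it by the identity to a self-map of $M$. This map collapses $\Gamma$ to a point. Outside arbitrarily small neighbourhoods of $\Gamma$ it agrees with symplectomorphisms $G_k$ of $M$.

Since $\Gamma$ is invariant, $\phi=G\phi_1G^{-1}$ is a well-defined homeomorphism, and it is the uniform limit of the maps $G_k\phi_1G_k^{-1}$. So $\phi$ is Hamiltonian, has exactly one fixed point, and is smooth elsewhere. It remains to estimate $\phi$ near $G(\Gamma)=0$.

Let $W$ be the union of the images under $\pm\iota$ of the closed cones supporting $d\chi_1(|\zeta_1|^2/|\zeta|^2)$. It approaches $\Gamma$ only at the saddles. In a thin neighbourhood of $\Gamma$, let $\phi_2$ be the map equal to $\varphi^\delta$ near the saddles and to $\phi_1$ elsewhere. Then $\phi_1=\phi_2$ off $W$. Moreover, $\phi_2$ preserves $\Gamma$ and is smooth except at its ends. We claim that
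$$\|D(G\phi_2G^{-1})(z)\|\le C|z|^{-1/2}.\tag{7}$$

Let $u=G^{-1}z=(q,p,w)$ lie near $\Gamma$ and outside fixed small neighbourhoods of the ends. Let $t$ and $t'$ be the exit times of $u$ and $\phi_2u$ from $B(0,R)$, so that $|z|=Re^{-t/2}$. The form of $Z$ gives
$$C^{-1}e^{-(1+2\theta)t}\le|p|+|w|^2\le Ce^{-(1-2\theta)t}.$$
Along $\Gamma$, the differential $D\phi_2$ preserves the axis and its symplectic orthogonal $\{dp=0\}$. Hence
$$p\circ\phi_2=O(|p|+|w|^2),\qquad w\circ\phi_2=O(|p|+|w|).\tag{8}$$
The same bounds hold for the $q$-derivatives of these functions, and for $\phi_2^{-1}$. Also $\partial_w(p\circ\phi_2)=O(|p|+|w|)$. It follows that $|t-t'|\le C_0\theta t+C$, where $C_0$ denotes absolute constants.

Put $\Delta_t=\operatorname{diag}(1,e^t,e^{t/2})$. The linearized equation of $Z$ is triangular, and integrating it bounds $\Delta_tDZ^{-t}$ and $DZ^{t'}\Delta_{t'}^{-1}$ by $Ce^{C_0\theta t}$ along our orbits. By (8) and the accompanying derivative bounds, the same estimate holds for $\Delta_{t'}D\phi_2\Delta_t^{-1}$.

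Near the points in question, $G$ is $e^{-t/2}Z^t$, respectively $e^{-t'/2}Z^{t'}$, up to maps with bounded derivatives. Thus the norm in (7) is at most $Ce^{C_0\theta t}$. This gives (7) when $\theta$ is small.

Near an end of $\Gamma$, the map $\phi_2$ commutes with some $Z^{-T}$, $T>0$. So $G\phi_2G^{-1}$ commutes there with a homothety, and (7) propagates from a fundamental shell about the end to all deeper points. This proves (7). In particular, $G\phi_2G^{-1}$ is $C^{1/2}$.

On each cone of $G(W)$ we have $\phi=(G\varphi^\delta\iota)\,\Psi^a\,(G\iota)^{-1}$, with $-\iota$ in place of $\iota$ where appropriate. The two outer maps commute with homotheties and are diffeomorphisms off the vertex, so they are bi-Lipschitz. By (6), $\phi$ is $C^{1/3}$ on each of these cones.

Off the cones, $\phi$ equals $G\phi_2G^{-1}$. Splitting a segment at points where it meets their boundaries, we conclude that $\phi$ is $C^{1/3}$. The same argument applies to $\phi^{-1}$. ∎
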